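\documentclass{lmcs}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\lay}{\mathbin{\blacktriangleright}}
\newcommand{\gimp}{\mathbin{{-}\mkern-4mu{\blacktriangleright}}}
\newcommand{\limp}{\mathbin{{\blacktriangleright}\mkern-4mu{-}}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\ILGL}{\mathrm{ILGL}}
\newcommand{\Run}{\mathrm{Run}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Fr}{\mathcal{F}_{\M}}
\newcommand{\one}{\langle 1\rangle}
\newcommand{\two}{\langle 2\rangle}

\begin{document}

\title[Undecidability of Unification and Admissibility]{Layered Graph Logic and Modal Logic K:\\ Undecidability of Unification and Admissibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent To model a system in a logic, one must be able to find assertions that make an entailment hold, and to recognise rules that can safely be added to the calculus. These are the unification and admissibility problems, and both are decidable for intuitionistic logic. We prove that both are undecidable for intuitionistic layered graph logic (ILGL) and for its classical companion, although provability in these logics is decidable. The proof first shows that unification and admissibility are undecidable in the basic modal logic $\K$, and hence in the description logic $\mathcal{ALC}$, already with one variable and no parameters. This answers a question left open by Wolter and Zakharyaschev. The new ingredient is the colour reduction of Cole and Vishkin, which we use to merge arbitrarily many substitutions into one. We then consider the bunched logics above ILGL. For an extension by any choice of associativity, exchange, weakening and contraction, unification with parameters is decidable exactly when the logic collapses to intuitionistic logic. Finally, we show that admissibility is undecidable in the bounded full Lambek calculus and in multiplicative-additive linear logic.
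\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A logic used for systems modelling is seldom handed a finished entailment. The modeller knows some of the assertions involved and has to find the others: an invariant, the specification of a missing component, or a description of the part of a system that an operation leaves alone. Bi-abduction in Separation Logic \cite{CDOY11,JL} is a well-known instance. The general task is \emph{unification}: given a sequent that contains unknowns, decide whether some substitution of formulae for them makes it provable. A related task arises in the design of proof systems. A rule is \emph{admissible} if adding it produces no new theorems, and one would like to recognise the rules that have this property.

Bunched logics, which began with the logic BI of O'Hearn and Pym \cite{OP99}, describe the composition of systems by adding a multiplicative conjunction and its implications to intuitionistic or classical logic. In the layered graph logic LGL \cite{CMP14}, this conjunction places one graph over another, and is neither commutative nor associative. Docherty and Pym \cite{DP18} study the intuitionistic version, ILGL. They prove it complete for layered graph models, and decidable by way of the finite embeddability property. They propose to rebuild the other bunched logics by adding structure to ILGL, and to look for an analogue of bi-abduction in the layered setting. Much is now known about provability in this hierarchy. It is undecidable for Boolean BI \cite{KNSS95} and for BI itself \cite{GJKR26}, while weakening restores decidability \cite{GJ17}.

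In this paper we show that unification and admissibility are undecidable at the very bottom of the hierarchy, in ILGL and LGL. The cause is a feature that they share with many other logics: they contain a modality that need not be transitive. Our central result is accordingly about the smallest normal modal logic. \emph{Unification and admissibility in $\K$ are undecidable, even for formulae with a single variable.}

These problems have a long history. Friedman \cite{Fri75} asked whether admissibility is decidable for intuitionistic logic. Rybakov \cite{Ryb92,Ryb97} proved that it is, even with parameters, and did the same for transitive modal logics such as $\mathsf{K4}$ and $\mathsf{S4}$. Ghilardi \cite{Ghi99} explained the intuitionistic case through finite complete sets of unifiers, which need not exist in $\K$, as Je\v{r}\'abek \cite{Jer15} showed. On the negative side, Chagrov \cite{Cha92} constructed a decidable modal logic whose admissibility problem is undecidable. The work closest to ours is that of Wolter and Zakharyaschev \cite{WZ08}. They proved both problems undecidable for $\K$ extended with the universal modality or with nominals, and left open the case of $\K$ itself. That case has been a central question of the subject \cite{BG11,vGM23}, and we know of no earlier solution.

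We take the first half of our argument from \cite{WZ08}, which builds on Chagrov's encoding of counter machines (see \cite[Chapter 16]{CZ97}). A machine halts exactly when finitely many instances of a certain formula are jointly inconsistent. Every point of a model then refutes some instance. However, different points need different instances, and a unifier must serve them all at once. The universal modality and nominals allow the points to agree on one choice.

Our contribution is to do without agreement. Colour each point by the instance it needs. Where nearby points have the same colour, one substitution can imitate the right instance. Where they do not, the substitution exhibits the disagreement, and we arrange for this to satisfy the formula too. The obstacle is that the number of colours depends on the computation, whereas the formula is fixed in advance. We overcome it with the colour reduction of Cole and Vishkin \cite{CV86}, in the form suited to the weak colourings of Naor and Stockmeyer \cite{NS95}. Distributed algorithms have been used to build definable colourings before, in descriptive combinatorics \cite{Ber23}.

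The paper proceeds as follows. Section~\ref{sec:logics} sets up the logics and the decision problems. Section~\ref{sec:K} proves the theorem for $\K$. Section~\ref{sec:layered} transfers it to every logic between ILGL and commutative LGL, and to several modal logics. Section~\ref{sec:structural} treats structural rules by two further arguments. The first determines which combinations of the usual four rules give ILGL a decidable unification problem with parameters. The second deals with admissibility in associative logics that lack intuitionistic implication. Section~\ref{sec:conclusions} lists the questions that remain.

\section{Logics \& Decision Problems}\label{sec:logics}

\subsection{The Logics}

The \emph{logic} of a class of algebras with bounded lattice reducts is the set of sequents $\varphi\vdash\psi$ such that $\varphi\le\psi$ holds identically in the class. We call these sequents \emph{provable}. A \emph{model} of a logic is an algebra in which all its sequents hold identically. A logic $L$ lies \emph{between} $L_0$ and $L_1$ if $L_0\subseteq L\subseteq L_1$, where the languages may grow from left to right.

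\begin{defi}[Layered Heyting algebra \cite{DP18}]
A \emph{layered Heyting algebra} is a Heyting algebra with binary operations $\lay$, $\gimp$ and $\limp$ such that
\[
a\lay b\le d\quad\text{iff}\quad a\le b\gimp d\quad\text{iff}\quad b\le a\limp d .
\]
ILGL is the logic of these algebras, and LGL is the logic of the Boolean ones. \qed
\end{defi}

By \cite[Sections 3 and 4]{DP18}, ILGL is decidable, and its sequents are exactly those valid in all layered graph models. LGL is decidable as well \cite{Bus11}. For a set $S$ of the laws
\[
\begin{array}{llll}
(\mathrm{A})& a\lay(b\lay d)=(a\lay b)\lay d, \qquad & (\mathrm{E})& a\lay b=b\lay a,\\
(\mathrm{W})& a\lay b\le a\wedge b, & (\mathrm{C})& a\le a\lay a,
\end{array}
\]
let $\ILGL_S$ be the logic of the layered Heyting algebras that satisfy $S$. BI is obtained from $\ILGL_{\mathrm{AE}}$ by adding a unit for $\lay$. In \emph{affine BI} this unit is $\top$, and in \emph{Boolean BI} the algebras are Boolean. Commutative LGL is LGL with (E).

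The modal logic $\K$ is the logic of \emph{modal algebras}: Boolean algebras with an operation $\Box$ that preserves finite meets, including $\top$. We put $\Diamond=\neg\Box\neg$ and identify a modal formula $\varphi$ with the sequent $\top\vdash\varphi$. A formula is provable in $\K$ iff it holds at every point of every Kripke frame under every valuation \cite{CZ97}. A formula is \emph{closed} if it contains no variables.

\subsection{Unification \& Admissibility}

\begin{defi}[Unification]
Let the variables of a sequent be divided into \emph{unknowns} and \emph{parameters}. A \emph{unifier} of the sequent in $L$ is a substitution for the unknowns that makes it provable in $L$. \emph{Unification with parameters} is the problem of deciding whether a unifier exists. \emph{Unification} is the special case in which there are no parameters. \qed
\end{defi}

\begin{exa}[Invariants]
Let $\alpha$ describe an initial system, $\beta$ the layers that may be placed beneath it, and $\gamma$ a safety property. An invariant that establishes safety is a common unifier of $\alpha\vdash x$, of $x\lay\beta\vdash x$ and of $x\vdash\gamma$, where $x$ is the only unknown. Using $\wedge$ and $\rightarrow$, the three sequents can be merged into one. \qed
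\end{exa}

\begin{defi}[Admissibility]
A \emph{rule} consists of finitely many sequents, its premisses, and one further sequent, its conclusion. It is \emph{admissible} in $L$ if every substitution that makes all the premisses provable makes the conclusion provable. \qed
\end{defi}

\begin{lem}\label{lem:basic}
Let $L$ be a logic in which $\top\vdash\bot$ is not provable.
\begin{enumerate}
\item If a sequent has a unifier in $L$, then in every model of $L$, and for all values of the parameters, some values of the unknowns make it true.
\item A sequent without parameters has a unifier iff the rule with that premiss and with conclusion $\top\vdash\bot$ is not admissible.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), evaluate the unifier in the model, giving arbitrary values to its variables other than the parameters. Part (2) restates the definitions.
\end{proof}

\subsection{Counter Machines}

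A \emph{machine} $\M$ has two counters and finitely many states, among them an initial state $q_0$ and a halting state $q_h$. Each state $q\ne q_h$ carries exactly one instruction, of one of two forms, where $i\in\{1,2\}$:
\begin{itemize}
\item $\mathrm{inc}_i(q')$: increment counter $i$ and go to $q'$;
\item $\mathrm{dec}_i(q',q'')$: if counter $i$ is positive, decrement it and go to $q'$; otherwise go to $q''$.
\end{itemize}
A configuration $(q,m,n)$ is \emph{reachable} if it occurs in the run from $(q_0,0,0)$. The machine \emph{halts} if a reachable configuration has state $q_h$. The set of halting machines is $\Sigma^0_1$-complete \cite{Min67}.

\section{Undecidability for K}\label{sec:K}

Fix a machine $\M$. We construct a modal formula $\psi_\M(x)$ and a frame $\Fr$. If $\M$ halts, the formula will have a unifier. If not, it will fail at one point of $\Fr$ under every valuation.

\subsection{Encoding the Machine}

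This subsection adapts the encoding of \cite{WZ08}. Take as \emph{labels} the states of $\M$ and three further symbols $\mathsf r,\mathsf a,\mathsf z$. Identify the labels with the numbers $0,\dots,k-1$.

\begin{defi}[The frame $\Fr$]
The \emph{main points} of $\Fr$ are a point $o$, the reachable configurations, and the \emph{counter points} $a_m,b_m$ for $m\in\mathbb N$. For every reachable $(q,m,n)$ there are edges
\[
o\to(q,m,n),\qquad (q,m,n)\to a_m,\qquad (q,m,n)\to b_n,
\]
and for every $m$ there are edges
\[
a_{m+1}\to a_m,\qquad b_{m+1}\to b_m,\qquad a_m\to o,\qquad b_m\to o .
\]
The point $o$ has label $\mathsf r$, the point $(q,m,n)$ has label $q$, every $a_m$ has label $\mathsf a$, and both $a_0$ and $b_0$ have label $\mathsf z$. The remaining points form a chain $t_{k-1}\to\cdots\to t_0$, and a main point has an edge to $t_\ell$ iff it has label $\ell$. \qed
\end{defi}

For a label $\ell$, define the closed formula
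\[
\lambda_\ell=\Diamond(\Diamond^{\ell}\top\wedge\Box^{\ell+1}\bot)\wedge\Diamond^k\top .
\]
Every main point begins an infinite path, whereas the longest path from $t_\ell$ has length $\ell$. Hence $\lambda_\ell$ holds in $\Fr$ exactly at the main points with label $\ell$. Put
\[
R=\lambda_{\mathsf r},\qquad A=\lambda_{\mathsf a},\qquad Z=\lambda_{\mathsf z},\qquad G=\neg R\wedge\Diamond R .
\]
In $\Fr$, the formula $R$ holds only at $o$, and $G$ holds exactly at the counter points. Next, put
\begin{gather*}
\one\varphi=\Diamond(A\wedge G\wedge\varphi),\qquad
\two\varphi=\Diamond(\neg A\wedge G\wedge\varphi),\\
C_q(\varphi,\varphi')=\Diamond(\lambda_q\wedge\one\varphi\wedge\two\varphi').
\end{gather*}

\begin{defi}[The formula $\Run$]
$\Run(x)$ is the conjunction of $C_{q_0}(Z,Z)$, of $\neg C_{q_h}(\top,\top)$, and of the following implications for each state $q\neq q_h$, according to its instruction:
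\[
\begin{array}{lll}
\mathrm{inc}_1(q'): & C_q(x,x)\rightarrow C_{q'}(\one x,x);\\[2pt]
\mathrm{inc}_2(q'): & C_q(x,x)\rightarrow C_{q'}(x,\two x);\\[2pt]
\mathrm{dec}_1(q',q''): & C_q(\one x,x)\rightarrow C_{q'}(x,x), & C_q(Z,x)\rightarrow C_{q''}(Z,x);\\[2pt]
\mathrm{dec}_2(q',q''): & C_q(x,\two x)\rightarrow C_{q'}(x,x), & C_q(x,Z)\rightarrow C_{q''}(x,Z).
\end{array}
\]
\qed
\end{defi}

\begin{lem}\label{lem:diverge}
If $\M$ does not halt, then $\Run(x)$ holds at $o$ under every valuation on $\Fr$.
\end{lem}

\begin{proof}
The formula $C_q(\varphi,\varphi')$ holds at $o$ iff there is a reachable $(q,m,n)$ with $a_m\vDash\varphi$ and $b_n\vDash\varphi'$. Moreover, $a_m\vDash Z$ iff $m=0$, and $a_m\vDash\one x$ iff $m>0$ and $a_{m-1}\vDash x$. The same holds for the points $b_n$, with $\two$ in place of $\one$.

So the first conjunct holds because $(q_0,0,0)$ is reachable, and the second because $\M$ does not halt. If a configuration witnesses the antecedent of one of the implications, then the next configuration of the run witnesses its consequent.
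\end{proof}

\begin{lem}\label{lem:instances}
If $\M$ halts, then there are closed formulae $\gamma_0,\dots,\gamma_{N-1}$ such that $\bigvee_{i<N}\neg\Run(\gamma_i)$ is provable in $\K$.
\end{lem}

\begin{proof}
Let $\alpha_m=\one^mZ$ and $\beta_n=\two^nZ$, and put
\[
\gamma_{m,n}=(A\wedge\alpha_m)\vee(\neg A\wedge\beta_n).
\]
In $\K$, the formula $\one\gamma_{m,n}$ is equivalent to $\one\alpha_m$, and $\two\gamma_{m,n}$ is equivalent to $\two\beta_n$. Take as the $\gamma_i$ all the $\gamma_{m,n}$ with $m$ and $n$ at most the largest counter value of the run.

Suppose that a point $w$ of some frame satisfies every $\Run(\gamma_i)$. We show, by induction along the run, that $w\vDash C_q(\alpha_m,\beta_n)$ for each reachable $(q,m,n)$. The initial case is a conjunct of $\Run$. If $q$ carries $\mathrm{inc}_1(q')$, then $\Run(\gamma_{m,n})$ gives
\[
C_q(\alpha_m,\beta_n)\rightarrow C_{q'}(\alpha_{m+1},\beta_n).
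\]
Suppose that $q$ carries $\mathrm{dec}_1(q',q'')$. If $m>0$, then $\Run(\gamma_{m-1,n})$ gives $C_q(\alpha_m,\beta_n)\rightarrow C_{q'}(\alpha_{m-1},\beta_n)$. If $m=0$, then $\Run(\gamma_{0,n})$ gives $C_q(\alpha_0,\beta_n)\rightarrow C_{q''}(\alpha_0,\beta_n)$. The second counter is symmetric. At the end of the run we obtain $w\vDash C_{q_h}(\top,\top)$, which contradicts the second conjunct of $\Run$.
\end{proof}

\subsection{Definable Colourings}

We now work in arbitrary frames. A point is \emph{within $n$ steps} of $w$ if some directed path of length at most $n$ leads to it from $w$. A \emph{root} is a point that satisfies $R$, and a \emph{neighbour} of $w$ is a root within four steps of $w$. The neighbour relation need not be symmetric, and a point may have infinitely many neighbours. The formula
\[
E_n\varphi=\bigvee_{i=0}^{n}\Diamond^i(R\wedge\varphi)
\]
says that $\varphi$ holds at some root within $n$ steps.

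\begin{defi}[Colouring]
An \emph{$N$-colouring} $c$ is a list $c_0,\dots,c_{N-1}$ of closed formulae, exactly one of which holds at each point of each frame. We write $c(w)=i$ if $w\vDash c_i$. A point $w$ is \emph{split} by $c$ if it has a neighbour $v$ with $c(v)\ne c(w)$. \qed
\end{defi}

\begin{lem}[Colour reduction, cf.\ \cite{CV86,NS95}]\label{lem:reduction}
For every colouring $c$ there is a colouring $d$ with at most six colours such that, in every frame, each point split by $c$ is split by $d$.
\end{lem}

\begin{proof}
Let $c$ have $N\ge7$ colours, and put $h=\lceil\log_2N\rceil$. Then $2h<N$. By induction on $N$, it suffices to find a $2h$-colouring $c'$ that splits every point split by $c$.

Write the colours in binary with $h$ digits. If $w$ is split by $c$, let $j(w)$ be the least position at which $c(w)$ differs from the colour of some neighbour of $w$. Otherwise let $j(w)=0$. Define
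\[
c'(w)=\bigl(j(w),\ \text{the digit of $c(w)$ in position $j(w)$}\bigr).
\]
This value is determined by $c(w)$ and the set of colours of the neighbours of $w$. Each colour of $c'$ is therefore defined, uniformly in all frames, by a Boolean combination of the closed formulae $c_i$ and $E_4c_i$.

Let $w$ be split by $c$, and choose a neighbour $v$ such that $c(v)$ and $c(w)$ differ in position $j(w)$. If $j(v)\ne j(w)$, then $c'(v)$ and $c'(w)$ differ in their first components. If $j(v)=j(w)$, they differ in their second components. So $w$ is split by $c'$.
\end{proof}

By looking a bounded distance further, we can replace the six colours by a single truth value.

\begin{lem}\label{lem:bit}
For every colouring $c$ there is a closed formula $U$ with the following property. If $w$ is a root of any frame, and every root within $20$ steps of $w$ is split by $c$, then $w\vDash E_{20}U\wedge E_{20}\neg U$.
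\end{lem}

\begin{proof}
Take $d$ from Lemma~\ref{lem:reduction} and let $U=\bigvee_{i<j}(d_i\wedge E_4d_j)$. Thus $U$ holds at the points that have a neighbour of greater $d$-colour.

Suppose that every root within $20$ steps of $w$ satisfies $U$. Put $w_0=w$ and, for $i=0,\dots,5$, choose a neighbour $w_{i+1}$ of $w_i$ with $d(w_{i+1})>d(w_i)$. This is possible because $w_i$ is a root within $4i\le20$ steps of $w$. We obtain seven different colours, a contradiction.

Suppose instead that no root within $20$ steps of $w$ satisfies $U$. Each of these roots is split by $d$, and so has a neighbour of smaller $d$-colour. The same construction, with decreasing colours, again gives seven different colours.
\end{proof}

The formula $U$ depends on $c$, but the bound $20$ does not. This is what allows us to write down the unification problem without knowing how long the machine runs.

\subsection{Merging the Instances}

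Define
\[
\psi_\M(x)\;=\;R\rightarrow\bigl(E_{20}\neg\Run(x)\ \vee\ (E_{20}\,x\wedge E_{20}\neg x)\bigr).
\]
This formula is computable from $\M$, and $x$ is its only variable.

\begin{prop}\label{prop:main}\leavevmode
\begin{enumerate}
\item If $\M$ does not halt, then $\psi_\M(x)$ fails at $o$ under every valuation on $\Fr$.
\item If $\M$ halts, then $\psi_\M(\theta)$ is provable in $\K$ for some closed formula $\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The point $o$ is the only root of $\Fr$. The first disjunct therefore fails at $o$ by Lemma~\ref{lem:diverge}. The second fails because $o$ cannot satisfy both $x$ and $\neg x$.

(2) Take $\gamma_0,\dots,\gamma_{N-1}$ from Lemma~\ref{lem:instances}. By that lemma, the formulae
\[
c_i=\neg\Run(\gamma_i)\wedge\bigwedge_{j<i}\Run(\gamma_j)\qquad(i<N)
\]
form a colouring $c$. Let $U$ be given by Lemma~\ref{lem:bit}, and put
\[
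\theta=(R\wedge U)\ \vee\ \Bigl(\neg R\wedge\bigvee_{i<N}\bigl(\Diamond(R\wedge c_i)\wedge\gamma_i\bigr)\Bigr).
\]
Let $w$ be a root of any frame. We show that one of the two disjuncts in $\psi_\M(\theta)$ holds at $w$.

Suppose first that every root within $20$ steps of $w$ is split by $c$. The formulae $\theta$ and $U$ agree at roots, so Lemma~\ref{lem:bit} gives $w\vDash E_{20}\theta\wedge E_{20}\neg\theta$.

Otherwise there is a root $v$ within $20$ steps of $w$ that is not split by $c$. Let $i=c(v)$, and consider a point $y$ within three steps of $v$ that satisfies $G$. Then $y$ is not a root, and at least one successor of $y$ is a root. Every such successor is a neighbour of $v$, and so has colour $i$. Hence $y\vDash\Diamond(R\wedge c_j)$ iff $j=i$, and $\theta$ agrees with $\gamma_i$ at $y$. It follows that $G\wedge\theta$ and $G\wedge\gamma_i$ agree at all points within three steps of $v$.

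In $\Run(x)$, the variable occurs only in conjunction with $G$, and only in the scope of at most three modalities. So $\Run(\theta)$ and $\Run(\gamma_i)$ agree at $v$. The latter is false there, because $v\vDash c_i$. Thus $w\vDash E_{20}\neg\Run(\theta)$.
\end{proof}

\begin{thm}[Undecidability for $\K$]\label{thm:K}
Unification in $\K$ is $\Sigma^0_1$-complete, and admissibility in $\K$ is $\Pi^0_1$-complete. Both statements hold already for inputs with one variable.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:main}, and Lemma~\ref{lem:basic}(1) applied to the algebra of subsets of $\Fr$, the formula $\psi_\M$ has a unifier iff $\M$ halts. With Lemma~\ref{lem:basic}(2), this gives both lower bounds. Since $\K$ is decidable, unifiability and non-admissibility are recursively enumerable, by a search through all substitutions.
\end{proof}

\section{Extension to Layered Graph Logics}\label{sec:layered}

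Proposition~\ref{prop:main} transfers to any logic in which a suitable box can be defined. A double negation translation removes the need for classical additives.

Let $f(y)$ be a formula in the variable $y$ and possibly some parameters. Write modal formulae using $\bot$, $\wedge$, $\rightarrow$ and $\Box$ only. Define $\varphi^f$ by $x^f=\neg\neg x$ and $(\Box\varphi)^f=\neg\neg f(\varphi^f)$, the translation commuting with the other connectives.

\begin{defi}[Representation of a frame]
An operation $F$ on the subsets of a set $\Omega$ \emph{represents} $\Fr$ if $\Omega$ contains the points of $\Fr$ and, for each such point $w$ and each $Y\subseteq\Omega$, we have $w\in F(Y)$ iff $Y$ contains all successors of $w$ in $\Fr$. \qed
\end{defi}

\begin{lem}[Transfer]\label{lem:transfer}
Let $L$ be the logic of a class of Heyting algebras with further operations, in which $f$ preserves finite meets for all values of its parameters. Suppose that $L$ has a model whose Heyting reduct is a power set, and in which $f$ represents $\Fr$ for some values of the parameters. Then $\top\vdash\psi_\M^f$, with unknown $x$, has a unifier in $L$ iff $\M$ halts.
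\end{lem}

\begin{proof}
In a Heyting algebra, the elements fixed by $\neg\neg$ form a Boolean algebra under the inherited $\bot$, $\wedge$ and $\rightarrow$. Both $\neg\neg$ and $f$ preserve finite meets, so $\neg\neg f$ makes this a modal algebra. The value of $\varphi^f$ is the value of $\varphi$ in that modal algebra, with $x$ interpreted as $\neg\neg x$. If $\M$ halts and $\theta$ is given by Proposition~\ref{prop:main}(2), it follows that $x\mapsto\theta^f$ is a unifier.

In the power set model, give $x$ any value $X$. By induction on $\varphi$, a point of $\Fr$ belongs to the value of $\varphi^f$ iff it satisfies $\varphi$ in $\Fr$ under the restriction of $X$. If $\M$ does not halt, the value of $\psi_\M^f$ therefore omits $o$. By Lemma~\ref{lem:basic}(1), there is no unifier.
\end{proof}

\begin{thm}[Undecidability for layered graph logics]\label{thm:layered}\leavevmode
\begin{enumerate}
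\item Unification and admissibility are undecidable in every logic between ILGL and commutative LGL, already with one variable.
\item Unification with one unknown and two parameters is undecidable in every logic between ILGL and Boolean BI.
\end{enumerate}
\end{thm}

\begin{proof}
Let $W$ be the set of points of $\Fr$. In any layered Heyting algebra, the maps $y\mapsto b\gimp y$ and $y\mapsto b\rightarrow y$ are right adjoints, and so preserve finite meets. It remains to supply the models required by Lemma~\ref{lem:transfer}.

(1) Take $f(y)=\top\gimp y$. Let $\Omega=W\cup\{e\}$ for a new point $e$. For $X,Y\subseteq\Omega$, let $X\lay Y$ consist of the points $v$ for which there is an edge $w\to v$ of $\Fr$ with $(w,e)\in X\times Y$ or $(e,w)\in X\times Y$. This operation is commutative and preserves arbitrary unions in each argument. It thus has residuals, and we obtain a model of commutative LGL. For $w\in W$, the set $\{w\}\lay\Omega$ consists of the successors of $w$, so $f$ represents $\Fr$. The claim about admissibility follows from Lemma~\ref{lem:basic}(2).

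(2) Take $f(y)=p\gimp(s\rightarrow y)$. Let $\Omega$ be the free abelian group on $W$. Its subsets, under elementwise addition, form a model of Boolean BI. Interpret $s$ as $W$, and $p$ as the set of differences $v'-v$ for the edges $v\to v'$ of $\Fr$. The frame has no loops. So for $w\in W$, an element $w+v'-v$ of this kind lies in $W$ iff $v=w$, in which case it equals $v'$. Thus $f$ represents $\Fr$.
\end{proof}

A \emph{basis} for the admissible rules of a logic is a set of admissible rules from which, together with the logic, all the others can be derived.

\begin{cor}\label{cor:basis}
In each of ILGL, LGL and $\K$, unification is $\Sigma^0_1$-complete and admissibility is $\Pi^0_1$-complete. The size of a smallest unifier has no computable bound, and the admissible rules have no recursively enumerable basis.
\end{cor}

\begin{proof}
The three logics are decidable, so completeness follows as in Theorem~\ref{thm:K}. A computable bound would decide unification. A recursively enumerable basis would make admissibility recursively enumerable.
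\end{proof}

By contrast, the finite embeddability property proved in \cite{DP18} makes it decidable whether a rule holds in all layered Heyting algebras.

\begin{cor}\label{cor:modal}
Unification and admissibility are undecidable in multimodal $\K$ (that is, in $\mathcal{ALC}$), in the basic tense logic, and in the logic of Heyting algebras with an operation $\Box$ that preserves finite meets. Unification with parameters is undecidable in every logic between $\K$ and $\mathsf{KTB}$, the logic of reflexive symmetric frames.
\end{cor}

\begin{proof}
For the first claim, use $f(y)=\Box y$ and the frame $\Fr$. Interpret the past modality by the converse relation, and any other modality by the empty relation.

For the second, replace each edge $w\to v$ of $\Fr$ by an undirected path $w,e_1,e_2,v$ with new inner points, and add all loops. Let the parameter $p_0$ hold at the old points, $p_1$ at the points $e_1$, and $p_2$ at the points $e_2$. Then $\Box(p_1\rightarrow\Box(p_2\rightarrow\Box(p_0\rightarrow y)))$ represents $\Fr$.
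\end{proof}

\section{Structural Rules}\label{sec:structural}

\subsection{A Dichotomy for Unification}

The boxes of Theorem~\ref{thm:layered} cannot represent $\Fr$ in the presence of weakening, since (W) gives $y\le b\gimp y$. We therefore merge instances in a second way, using the left adjoint that a bunched logic supplies for each such box. We choose disjoint regions greedily, as in the marker lemma of symbolic dynamics \cite{Kri82}, and use a different instance in each region.

We reduce from a theorem of Shehtman \cite{She78} (see also \cite[Chapter 16]{CZ97}): there is an intuitionistic formula $\chi(\vec x)$ such that the intermediate logic $L_\chi$ axiomatised by $\chi$ is undecidable. Recall that $\eta\in L_\chi$ iff a finite conjunction of substitution instances of $\chi$ intuitionistically implies $\eta$. If $\eta\notin L_\chi$, then the Lindenbaum algebra of $L_\chi$ validates $\chi$ and refutes $\eta$.

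Given an intuitionistic formula $\eta$, rename its variables apart from $\vec x$ and treat them as parameters. Let $p$ be one more parameter, and write
\[
\blacklozenge y=y\lay p,\qquad \blacksquare y=p\gimp y .
\]
Then $\blacklozenge a\le b$ iff $a\le\blacksquare b$. Consider the following sequent, with unknowns $\vec x$:
\[
\blacksquare\chi(\vec x)\wedge\blacksquare\neg\blacklozenge\bigl(\blacksquare\chi(\vec x)\rightarrow\blacksquare\eta\bigr)\ \vdash\ \blacksquare\eta. \tag{$P_\eta$}
\]

\begin{lem}\label{lem:markers}
If $\eta\in L_\chi$, then $P_\eta$ has a unifier in ILGL.
\end{lem}

\begin{proof}
We calculate in an arbitrary layered Heyting algebra. Choose tuples of formulae $\vec\gamma_i$, for $i<N$, with $\bigwedge_i\chi(\vec\gamma_i)\le\eta$. Put $b=\blacksquare\eta$, so that $\bigwedge_i\blacksquare\chi(\vec\gamma_i)\le b$. Define, by recursion on $i$,
\[
V_i=\blacksquare\chi(\vec\gamma_i)\rightarrow b,\qquad
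W_i=V_i\wedge\bigwedge_{j<i}\blacksquare\neg D_j,\qquad
D_i=\blacklozenge W_i .
\]
For $j<i$ we have $W_i\le\blacksquare\neg D_j$, and so $D_i\wedge D_j=\bot$. Define the tuple $\vec\theta$ componentwise by $\theta_l=\bigvee_i(D_i\wedge\gamma_{i,l})$. Then $D_i\wedge\theta_l=D_i\wedge\gamma_{i,l}$. Having the same meet with $D_i$ is a congruence for the Heyting operations, so
\[
D_i\wedge\chi(\vec\theta)=D_i\wedge\chi(\vec\gamma_i).
\]
Since $W_i\le\blacksquare D_i$, it follows that $W_i\wedge\blacksquare\chi(\vec\theta)\le V_i\wedge\blacksquare\chi(\vec\gamma_i)\le b$. Thus $W_i\le V$ for all $i$, where $V=\blacksquare\chi(\vec\theta)\rightarrow b$.

Let $T=\blacksquare\chi(\vec\theta)\wedge\blacksquare\neg\blacklozenge V$, which is the left side of $P_\eta$ after substituting $\vec\theta$. From $W_j\le V$ we get $T\le\blacksquare\neg D_j$ for every $j$. Hence
\[
T\wedge V_i\ \le\ T\wedge W_i\ \le\ T\wedge V\ \le\ b .
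\]
So $T\le(\blacksquare\chi(\vec\gamma_i)\rightarrow b)\rightarrow b$ for every $i$. The map $y\mapsto(y\rightarrow b)\rightarrow b$ preserves finite meets and fixes $b$. Taking the meet over $i$ gives $T\le b$.
\end{proof}

\begin{lem}\label{lem:twomodels}
If $\eta\notin L_\chi$, then $P_\eta$ has no unifier in affine BI, and none in $\ILGL_{\mathrm{AEC}}$.
\end{lem}

\begin{proof}
Let $H$ be a Heyting algebra that validates $\chi$, and choose values of the parameters for which $\eta$ lies strictly below the top element $1_H$. We give a model of each logic in which $P_\eta$ fails for all values of $\vec x$. Lemma~\ref{lem:basic}(1) then applies.

For affine BI, add a new top element $\top$ to $H$. Let $\top$ be the unit of $\lay$, and put $a\lay b=\bot$ for $a,b\in H$. This product is associative and commutative. It is residuated: $b\gimp d$ is $\top$ if $b\le d$, is $d$ if $b=\top$, and is $1_H$ otherwise. Interpret $p$ as $1_H$. Identifying $\top$ with $1_H$ is a Heyting homomorphism onto $H$, so $\chi(\vec x)\ge1_H$ for all $\vec x$, while $\eta<1_H$. Thus $\blacksquare\chi(\vec x)=\top$ and $\blacksquare\eta=1_H$. As $\blacklozenge1_H=\bot$, the left side of $P_\eta$ is $\top$, and the sequent fails.

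For $\ILGL_{\mathrm{AEC}}$, use $H$ itself. Put $a\lay b=\bot$ if $a$ or $b$ is $\bot$, and $a\lay b=1_H$ otherwise. This product satisfies (A), (E) and (C). It is residuated: $b\gimp d$ is $1_H$ if $b=\bot$ or $d=1_H$, and is $\bot$ otherwise. Interpret $p$ as $1_H$. Then $\blacksquare\chi(\vec x)=1_H$ and $\blacksquare\eta=\bot$. The left side of $P_\eta$ is $1_H$, and the sequent fails again.
\end{proof}

\begin{thm}[Dichotomy]\label{thm:dichotomy}
Unification with parameters is undecidable in every logic between ILGL and affine BI, and in every logic between ILGL and $\ILGL_{\mathrm{AEC}}$. For $S\subseteq\{\mathrm A,\mathrm E,\mathrm W,\mathrm C\}$, it is decidable in $\ILGL_S$ iff $S$ contains both $\mathrm W$ and $\mathrm C$.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:markers} and~\ref{lem:twomodels}, in any logic of the two intervals $P_\eta$ has a unifier iff $\eta\in L_\chi$. If $\mathrm C\notin S$, then $\ILGL_S$ lies in the first interval, and if $\mathrm W\notin S$, it lies in the second. If both laws hold, then
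\[
a\wedge b\le(a\wedge b)\lay(a\wedge b)\le a\lay b\le a\wedge b .
\]
So $\lay$ is $\wedge$, both its residuals are $\rightarrow$, and $\ILGL_S$ is intuitionistic logic. There, unification with parameters is decidable by Rybakov's theorem \cite{Ryb92}.
\end{proof}

\subsection{Admissibility in Associative Logics}

With associativity, admissibility becomes undecidable even when intuitionistic implication is absent. We write the product as juxtaposition. Call a logic \emph{associative} if it is the logic of a class of algebras that carry a monoid operation distributing over finite joins in each argument.

Let $\mathbb B_N$ be the power set of $\{0,\dots,N\}^2$, with the product given by elementwise addition, sums outside the square being discarded. It is a model of Boolean BI. With the negation $X\mapsto\{v\mid (N,N)-v\notin X\}$, it is also a model of multiplicative-additive linear logic.

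\begin{thm}\label{thm:assoc}
Let $L$ be an associative logic such that every $\mathbb B_N$, as a bounded lattice with a monoid operation, expands to a model of $L$. Then admissibility in $L$ is undecidable. In particular, this holds for the bounded full Lambek calculus, with or without exchange and distributivity, and for multiplicative-additive linear logic.
\end{thm}

\begin{proof}
We use machines with two terminal states, $q_+$ and $q_-$, which are entered only with both counters empty. The machines that reach $q_+$ and those that reach $q_-$ form recursively inseparable sets. We associate with each machine a rule that is admissible in the first case and not admissible in the second. Zero tests are handled by branching, as in \cite{LMSS92}.

The variables are the states together with $a,b,r,s,z_1,z_2$. The conclusion is $q_0\vdash s$. The premisses are
\[
ar\vdash r,\quad rb\vdash r,\quad z_1b\vdash z_1\vee r,\quad az_2\vdash z_2\vee r,\quad r\vee z_1\vee z_2\vee q_+\vdash s,
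\]
and the following for each non-terminal state $q$, according to its instruction:
\[
\begin{array}{llll}
\mathrm{inc}_1(q'): & q\vdash aq'; \qquad& \mathrm{dec}_1(q',q''): & aq\vdash q'\vee r,\quad q\vdash q''\vee z_1;\\[2pt]
\mathrm{inc}_2(q'): & q\vdash q'b; & \mathrm{dec}_2(q',q''): & qb\vdash q'\vee r,\quad q\vdash q''\vee z_2 .
\end{array}
\]

Suppose that the machine reaches $q_+$, and that the premisses hold for some elements of a model. Then $a^mrb^n$, $z_1b^n$ and $a^mz_2$ all lie below $s$. Backward induction along the run gives $a^mqb^n\le s$ for every reachable $(q,m,n)$. For instance, if $q$ carries $\mathrm{dec}_1(q',q'')$, we use $a^mqb^n\le a^{m-1}q'b^n\vee r$ when $m>0$, and $qb^n\le q''b^n\vee z_1b^n$ when $m=0$. Hence $q_0\le s$, and the rule is admissible.

Suppose that the machine reaches $q_-$, and let $N\ge1$ bound the counters on its run. For $0\le m,n\le N$, put $[m,n]=a^{N-m}b^{N-n}$. Let $\sigma$ fix $a$ and $b$, and put
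\begin{gather*}
\sigma q=\bigvee\{[m,n]\mid(q,m,n)\text{ is reachable}\},\\
\sigma z_1=\bigvee\{[m,n]\mid m\ge1\},\qquad \sigma z_2=\bigvee\{[m,n]\mid n\ge1\},\\
\sigma r=\top(a^{N+1}\vee b^{N+1})\top,\qquad \sigma s=\sigma r\vee\sigma z_1\vee\sigma z_2 .
\end{gather*}
In every model we have
\[
a[m+1,n]=[m,n],\qquad [m,n+1]b=[m,n],\qquad a[0,n]\le\sigma r,\qquad [m,0]b\le\sigma r,
\]
whenever the terms are defined. These facts, with $\sigma q_+=\bot$, show that $\sigma$ makes the first five premisses provable. The others are checked one joinand $[m,n]$ of $\sigma q$ at a time. For $\mathrm{inc}_1(q')$, the configuration $(q',m+1,n)$ is reachable, so $[m,n]\le a(\sigma q')$. For $\mathrm{dec}_1(q',q'')$ with $m>0$, we have $a[m,n]\le\sigma q'$ and $[m,n]\le\sigma z_1$. With $m=0$, we have $a[m,n]\le\sigma r$ and $[m,n]\le\sigma q''$. The second counter is symmetric.

Finally, interpret $a$ as $\{(1,0)\}$ and $b$ as $\{(0,1)\}$ in $\mathbb B_N$. Then $\sigma r$ is empty, and $(N,N)$ belongs to $\sigma q_0$ but not to $\sigma s$. So $\sigma$ does not make the conclusion provable.
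\end{proof}

\section{Conclusions \& Further Work}\label{sec:conclusions}

Provability in ILGL is decidable, but no algorithm determines whether a sequent with one unknown assertion can be solved, or whether a proposed rule leaves the logic unchanged. The same is true of LGL, and already of $\K$. Among the extensions of ILGL by the four usual structural rules, unification with parameters is decidable only when the multiplicative connectives coincide with the additive ones.

For systems modelling, this means that a complete procedure for inferring assertions must restrict either the sequents or the solutions it considers. Practical bi-abduction does both, and our results do not rule it out. It would be useful to know which restrictions on the occurrences of unknowns are enough to restore decidability in ILGL.

Several cases are not settled here. For affine BI, and for the reflexive and symmetric modal logics of Corollary~\ref{cor:modal}, our reductions use parameters, and so say nothing about admissibility without parameters. Nor do they cover the full Lambek calculus with weakening, or the fragment of ILGL without intuitionistic implication.

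\begin{thebibliography}{99}

\bibitem{BG11}
F. Baader and S. Ghilardi.
\newblock Unification in modal and description logics.
\newblock {\em Log. J. IGPL}, 19(6):705--730, 2011.

\bibitem{Ber23}
A. Bernshteyn.
\newblock Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics.
\newblock {\em Invent. Math.}, 233:495--542, 2023.

\bibitem{Bus11}
W. Buszkowski.
\newblock Interpolation and FEP for logics of residuated algebras.
\newblock {\em Log. J. IGPL}, 19(3):437--454, 2011.

\bibitem{CDOY11}
C. Calcagno, D. Distefano, P. O'Hearn, and H. Yang.
\newblock Compositional shape analysis by means of bi-abduction.
\newblock {\em J. ACM}, 58(6), 2011.

\bibitem{Cha92}
A. Chagrov.
\newblock A decidable modal logic with the undecidable admissibility problem for inference rules.
\newblock {\em Algebra and Logic}, 31, 1992.

\bibitem{CZ97}
A. Chagrov and M. Zakharyaschev.
\newblock {\em Modal Logic}.
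\newblock OUP, 1997.

\bibitem{CV86}
R. Cole and U. Vishkin.
\newblock Deterministic coin tossing with applications to optimal parallel list ranking.
\newblock {\em Inf. Control}, 70(1):32--53, 1986.

\bibitem{CMP14}
M. Collinson, K. McDonald, and D. Pym.
\newblock A substructural logic for layered graphs.
\newblock {\em J. Log. Comp.}, 24(4):953--988, 2014.

\bibitem{DP18}
S. Docherty and D. Pym.
\newblock Intuitionistic layered graph logic: semantics and proof theory.
\newblock {\em Log. Methods Comput. Sci.}, 14(4:11), 2018. arXiv:1702.05795.

\bibitem{Fri75}
H. Friedman.
\newblock One hundred and two problems in mathematical logic.
\newblock {\em J. Symb. Log.}, 40(2):113--129, 1975.

\bibitem{GJ17}
N. Galatos and P. Jipsen.
\newblock Distributive residuated frames and generalized bunched implication algebras.
\newblock {\em Algebra Univers.}, 78(3):303--336, 2017.

\bibitem{GJKR26}
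N. Galatos, P. Jipsen, S. B. Knudstorp, and R. Ramanayake.
\newblock The logic of bunched implications is undecidable.
\newblock In {\em Proc. LICS 2026}, LIPIcs 380, 46:1--46:23, 2026. arXiv:2603.01595.

\bibitem{Ghi99}
S. Ghilardi.
\newblock Unification in intuitionistic logic.
\newblock {\em J. Symb. Log.}, 64(2):859--880, 1999.

\bibitem{vGM23}
S. van Gool and J. Marti.
\newblock Modal unification step by step.
\newblock In {\em Proc. UNIF 2023}, 2023.

\bibitem{Jer15}
E. Je\v{r}\'abek.
\newblock Blending margins: the modal logic K has nullary unification type.
\newblock {\em J. Log. Comp.}, 25(5):1231--1240, 2015.

\bibitem{JL}
P. Jipsen and T. Litak.
\newblock An algebraic glimpse at bunched implications and separation logic.
\newblock arXiv:1709.07063, 2017.

\bibitem{Kri82}
W. Krieger.
\newblock On the subsystems of topological Markov chains.
\newblock {\em Ergodic Theory Dynam. Systems}, 2:195--202, 1982.

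\bibitem{KNSS95}
\'A. Kurucz, I. N\'emeti, I. Sain, and A. Simon.
\newblock Decidable and undecidable logics with a binary modality.
\newblock {\em J. Log. Lang. Inf.}, 4:191--206, 1995.

\bibitem{LMSS92}
P. Lincoln, J. Mitchell, A. Scedrov, and N. Shankar.
\newblock Decision problems for propositional linear logic.
\newblock {\em Ann. Pure Appl. Log.}, 56:239--311, 1992.

\bibitem{Min67}
M. Minsky.
\newblock {\em Computation: Finite and Infinite Machines}.
\newblock Prentice-Hall, 1967.

\bibitem{NS95}
M. Naor and L. Stockmeyer.
\newblock What can be computed locally?
\newblock {\em SIAM J. Comput.}, 24(6):1259--1277, 1995.

\bibitem{OP99}
P. O'Hearn and D. Pym.
\newblock The logic of bunched implications.
\newblock {\em Bull. Symb. Log.}, 5(2):215--244, 1999.

\bibitem{Ryb92}
V. Rybakov.
\newblock Rules of inference with parameters for intuitionistic logic.
\newblock {\em J. Symb. Log.}, 57(3):912--923, 1992.

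\bibitem{Ryb97}
V. Rybakov.
\newblock {\em Admissibility of Logical Inference Rules}.
\newblock Elsevier, 1997.

\bibitem{She78}
V. Shehtman.
\newblock An undecidable superintuitionistic propositional calculus.
\newblock {\em Dokl. Akad. Nauk SSSR}, 240(3), 1978.

\bibitem{WZ08}
F. Wolter and M. Zakharyaschev.
\newblock Undecidability of the unification and admissibility problems for modal and description logics.
\newblock {\em ACM Trans. Comput. Log.}, 9(4), 2008.

\end{thebibliography}
\end{document}
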